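# Optimal degenerations of log Fano pairs for general convex profiles, and their finiteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** L. Wang attached an optimal degeneration of a log Fano pair to each smooth, strictly increasing, log-convex function $g$. We extend the construction to every convex function that is bounded below and has $g'(0)>0$. The minimizer is a truncation of the filtration of a special valuation. On a K-unstable pair this valuation is unique, even when $g$ is not strictly convex. We then prove that a fixed pair has only finitely many optimal degenerations as $g$ varies. The case $g(x)=(1+x)^2$ shows that the $L^2$-optimal Ding destabilizer exists as a filtration, is unique, and comes from a special valuation.

## 1. Introduction

We work over an algebraically closed field $\Bbbk$ of characteristic $0$. Let $(X,\Delta)$ be a log Fano pair of dimension $n$. Put $L=-(K_X+\Delta)$ and $R=\bigoplus_m R_m$, where $R_m=H^0(X,mL)$ and $m$ is sufficiently divisible. A filtration $\mathcal F$ of $R$ has a log canonical slope $\mu(\mathcal F)$ and a Duistermaat–Heckman probability measure $\mathrm{DH}_{\mathcal F}$. For $g:\mathbb R\to\mathbb R$ put
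$$\mathcal H_g(\mathcal F)=\int g\big(\mu(\mathcal F)-t\big)\,\mathrm{DH}_{\mathcal F}(dt).$$

### Known results

For $g=e^x$, Han–Li [HL1] and Blum–Liu–Xu–Zhuang [BLXZ] proved that $\mathcal H_g$ is minimized by a unique valuation. This valuation is special and leads to a two-step degeneration to a Kähler–Ricci soliton. The exponential case was recently extended to Fano fibration germs [HMQWZ].

To my knowledge, the most general result in $g$ is that of Wang [W, Theorem 1.1]. It gives the corresponding statement for $\mathbf H^g=\log\mathcal H_g$ when $g>0$ is smooth, strictly increasing and log-convex. Wang asked when different $g$ give the same degeneration [W, Question 1.4], and treated toric pairs and three families of threefolds. Delcroix [De] showed that weighted K-stability can depend on the weight.

The function $(1+x)^2$ is not covered by [W]. It governs the $L^2$-normalized Ding invariant, which is tied to the inverse Monge–Ampère flow. On Fano manifolds, Xia [Xia] found an optimal destabilizer among geodesic rays, and Hisamoto [Hi] proved the moment–weight equality. Hisamoto conjectured that the optimum is attained by a suitably generalized test configuration [Hi, after Theorem A]. The toric case is due to Yao [Y1]; see [Y2] for a recent account.

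### New results

A **profile** is a convex function $g:\mathbb R\to\mathbb R$ that is bounded below and is differentiable at $0$ with $g'(0)>0$. It need not be smooth, monotone or strictly convex.

If $g$ attains its infimum, let $-c<0$ be its largest minimum point. Otherwise let $c=\infty$. Put
$$h(x)=g(\max\{x,-c\}).$$
Then $h\le g$, and $h$ is convex, nondecreasing, and strictly increasing for $x\ge -c$.

Let $\mathrm{Val}$ be the set of valuations with finite log discrepancy $A=A_{X,\Delta}$, including the trivial one. For $v\in\mathrm{Val}$ put
$$\beta_g(v)=\int h\big(A(v)-t\big)\,\mathrm{DH}_v(dt).$$
Define filtrations $\mathcal N_v$ and $\mathcal N_v\wedge c$ by their order functions on $R_m\setminus\{0\}$:
$$\mathrm{ord}_{\mathcal N_v}(s)=v(s)-mA(v),\qquad \mathrm{ord}_{\mathcal N_v\wedge c}(s)=\min\{v(s)-mA(v),\,mc\}.$$
Below, *$g$-semistable* and *$g$-polystable* mean weighted K-semistable and K-polystable for the weight $h'$ (see §2).

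**Theorem A.** *Let $g$ be a profile.*

1. *The function $\beta_g$ attains its minimum at a special valuation $v_g$. The minimizer is unique, unless $(X,\Delta)$ is K-semistable and $g$ is affine near $0$. If $(X,\Delta)$ is K-semistable, the trivial valuation is a minimizer, and we take it as $v_g$.*
2. *The filtration $\mathcal N_{v_g}\wedge c$ minimizes $\mathcal H_g$, with value $\beta_g(v_g)$. If uniqueness holds in (1) and $g$ has at most one minimum point, every minimizer of $\mathcal H_g$ is equivalent to a shift of this filtration.*
3. *A special valuation minimizes $\beta_g$ if and only if its central fibre is $g$-semistable. In particular, the central fibre $(X_g,\Delta_g,\xi_g)$ of $v_g$ is $g$-semistable.*

Let $[0,T(v)]$ be the support of $\mathrm{DH}_v$. Call $g$ **regular** if it is smooth with $g'>0$ near $[A(v_g)-T(v_g),A(v_g)]$. For regular $g$ the known second step, (F7) below, applies. It gives a unique $g$-polystable degeneration $(Y_g,\Delta_{Y_g},\xi_g)$ of $X_g$, which carries a $g'$-soliton when $\Bbbk=\mathbb C$. Wang's functions are regular profiles with $g''>0$ and $c=\infty$, so we recover [W, Theorem 1.1].

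The next theorem is new even for Wang's class of functions.

**Theorem B.** *Let $(X,\Delta)$ be K-unstable.*

1. *For every profile $g$,*
$$\alpha(X_g,\Delta_g)\ge \frac1{2n}\Big(\frac{\alpha(X,\Delta)}2\Big)^{n+2}.$$
2. *There are finitely many log Fano pairs $(Z_i,\Delta_i)$ with actions of tori $\mathbb T_i$, relatively open rational polyhedral cones $C_i\subset N_{\mathbb R}(\mathbb T_i)$, and special valuations $v_{i,\xi}$ on $X$ with central fibre $(Z_i,\Delta_i,\xi)$ for $\xi\in C_i$, such that every $v_g$ is one of the $v_{i,\xi}$. In particular, the pairs $(X_g,\Delta_g)$ form finitely many isomorphism classes.*
3. *The pairs $(Y_g,\Delta_{Y_g})$, for $g$ regular, form finitely many isomorphism classes.*

Thus the equivalence relation in Wang's question has finitely many classes. Example 7.2 shows that it can have more than one.

Write $\mathbf D(\mathcal F)=\mu(\mathcal F)-\int t\,\mathrm{DH}_{\mathcal F}(dt)$ for the Ding invariant, and $\|\mathcal F\|_2^2$ for the variance of $\mathrm{DH}_{\mathcal F}$.

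**Corollary C.** *Let $(X,\Delta)$ be K-unstable and $g=(1+x)^2$. Then*
$$\sup_{\|\mathcal F\|_2>0}\frac{-\mathbf D(\mathcal F)}{\|\mathcal F\|_2}=\big(\beta_g(v_g)^{-1}-1\big)^{1/2}.$$
*The supremum is attained by $\mathcal N_{v_g}\wedge1$. Every maximizer is equivalent to this filtration after rescaling and shifting.*

This confirms Hisamoto's conjecture, with filtrations as the generalized test configurations. Truncation is necessary (Example 7.1). I make no claim about a second step when $g$ is not regular.

The existence proof follows [BLX, HL1, W], and the first variation follows [BLXZ]. Compatible divisors are used as in [AZ, LXZ], and degenerations are composed as in [LX, LWX, HL1]. The main new arguments are uniqueness without strict convexity, an $\alpha$-estimate independent of the weight, and the passage from boundedness to finiteness. The last is modelled on the finiteness of Kempf–Hesselink strata in GIT.

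## 2. Conventions and quoted results

Filtrations are decreasing, left continuous, multiplicative and linearly bounded. The shift $\mathcal F(a)$ adds $ma$ to orders on $R_m$. We freely replace $R$ by a Veronese subring $R^{(m)}$.

A valuation $v$ defines a filtration $\mathcal F_v$, whose measure $\mathrm{DH}_v$ has mean $S(v)$. We have $\alpha(X,\Delta)=\inf A/T$, and K-semistability means $S\le A$ on $\mathrm{Val}$. If $I^{(t)}_m$ is the base ideal of $\mathcal F^{mt}R_m$, then
$$\mu(\mathcal F)=\sup\{t:\mathrm{lct}(X,\Delta;I^{(t)}_\bullet)\ge1\}.$$

Let $|L|_{\mathbb Q}$ be the set of effective $\mathbb Q$-divisors that are $\mathbb Q$-linearly equivalent to $L$. A *complement* is a $\Gamma\in|L|_{\mathbb Q}$ with $(X,\Delta+\Gamma)$ log canonical. Its lc places form a finite union of quasi-monomial simplicial cones.

A quasi-monomial valuation $v$ is *special* if $\mathrm{gr}_vR$ is finitely generated and the central fibre $(X_v,\Delta_v)$ is klt. Here $X_v=\mathrm{Proj}\,\mathrm{gr}_vR$. The grading defines a vector $\xi_v$ in the real cocharacter space of a torus acting on this pair. The trivial valuation counts as special. We write $\mathbb T_\xi$ for the torus generated by a vector $\xi$.

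Facts (F1)–(F6) do not involve $g$.

**(F1) Measures** ([BHJ, §5], [BJ, §2], [BLXZ, §2.1]). The support of $\mathrm{DH}_{\mathcal F}$ is an interval $[\lambda_-,\lambda_+]$, with $\lambda_+=\sup\mathrm{ord}_{\mathcal F}(s)/m$. The function $\mathrm{DH}_{\mathcal F}([t,\infty))^{1/n}$ is concave for $t\le\lambda_+$. Hence
$$\mathrm{DH}_{\mathcal F}([t,\lambda_+])\ge\Big(\frac{\lambda_+-t}{\lambda_+-\lambda_-}\Big)^n\qquad(\lambda_-\le t<\lambda_+).\tag{2.1}$$
The measure is the law of the concave transform $G_{\mathcal F}$ on an Okounkov body, with normalized Lebesgue measure. If $\mathcal F\subset\mathcal G$, then $G_{\mathcal F}\le G_{\mathcal G}$ and $d_1(\mathcal F,\mathcal G)=\int(G_{\mathcal G}-G_{\mathcal F})$. *Equivalent* means $d_1=0$.

**(F2) Geodesics** ([BLXZ, §3]). Two filtrations $\mathcal F_0,\mathcal F_1$ have a common compatible basis $(s_i)$ of $R_m$. The empirical measures of the points $(\mathrm{ord}_{\mathcal F_0}s_i,\mathrm{ord}_{\mathcal F_1}s_i)/m$ converge weakly to a measure $\rho_{\mathcal F_0,\mathcal F_1}$ on $\mathbb R^2$. The DH measure of the geodesic $\mathcal F_t$ is its image under $(1-t)x+ty$, and $\mu(\mathcal F_t)\le(1-t)\mu(\mathcal F_0)+t\mu(\mathcal F_1)$.

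**(F3) Thresholds** ([Xu2, Proposition 3.46], [Xu1]). If $\mu=\mu(\mathcal F)<\lambda_+$, then $\mathrm{lct}(X,\Delta;I_\bullet^{(\mu)})=1$, and a quasi-monomial valuation computes this threshold.

**(F4) Complements.**

* (a) An lc place $v$ of a complement has $\mu(\mathcal F_v)=A(v)$. Conversely, a quasi-monomial $v$ with $\mu(\mathcal F_v)=A(v)<T(v)$ is an lc place of a complement [W, Theorem 2.13].
* (b) Special valuations are lc places of complements. Conversely, let $v$ be monomial on a log smooth model $\pi:(\tilde X,E)\to(X,\Delta)$ and an lc place of a complement $\Gamma$. Suppose $\pi_*^{-1}\Gamma$ dominates an effective ample $\mathbb Q$-divisor containing no stratum of $E$. Then $v$ is special [LXZ, Theorem 4.2].
* (c) The function $S$ is continuous on quasi-monomial simplicial cones [BLX, Proposition 2.4]. There are finitely many complements $\Gamma_j$ such that every divisorial lc place of a complement has the same $A$ and the same DH measure as an lc place of some $\Gamma_j$. This follows from boundedness of complements and invariance of log plurigenera; see [BLX, §§3–4] and the proof of [W, Theorem 4.9].

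**(F5) Special degenerations** ([HL1, §§2, 5], [Li]; see also the proof of [W, Theorem 4.14]). Weights refer to the canonical linearization.

* (a) A filtration whose graded ring is a finitely generated domain is a shift of $\mathcal N_v$ for a quasi-monomial $v$.
* (b) If $v$ is special, $\mathrm{gr}_vR$ is the anticanonical ring of the log Fano pair $(X_v,\Delta_v)$, and $\mathrm{gr}_v^\lambda R_m$ has $\xi_v$-weight $\lambda-mA(v)$. This identification is equivariant for any torus of automorphisms fixing $v$.
* (c) For a torus action and a vector $\xi$, the filtration $\mathcal N_\xi$ by $\xi$-weights is $\mathcal N_{\mathrm{wt}_\xi}$ for a special valuation $\mathrm{wt}_\xi$.
* (d) If $v$ is special, a filtration $\mathcal F$ of $R$ induces a filtration of $\mathrm{gr}_vR$ with the same DH measure and with slope at most $\mu(\mathcal F)$.

**(F6) Boundedness** (Jiang, Chen, Xu–Zhuang; see [LXZ, Theorem 2.13]). Log Fano pairs of fixed dimension and volume, with a fixed multiple of the boundary integral and $\alpha$ bounded away from $0$, form a bounded family.

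### Weighted stability

Let $h'$ be the right derivative of $h$. For $v\in\mathrm{Val}$ put
$$Q_v=\int h'(A(v)-x)\,\mathrm{DH}_v(dx),\qquad W_v(x)=\frac{h'(A(v)-x)}{Q_v},\qquad S_v(\mathcal F)=\int W_v(x)\,y\;d\rho_{\mathcal F_v,\mathcal F}.$$
Here $Q_v>0$, because $h'\ge g'(0)$ on $[0,\infty)$ and $\mathrm{DH}_v([0,A(v)])>0$. The weight $W_v$ is nonnegative and nonincreasing. We write $S_v(u)=S_v(\mathcal F_u)$ and $S_\xi=S_{\mathrm{wt}_\xi}$.

A triple $(Z,\Delta_Z,\xi)$ is **$g$-semistable** if $S_\xi(\mathcal F)\le\mu(\mathcal F)$ for all $\mathbb T_\xi$-invariant filtrations. For Wang's functions this is $g'$-weighted K-semistability [W, Definition 4.13].

A *degeneration* of the triple is the central fibre $(Z_u,\Delta_u,\xi)$ of a $\mathbb T_\xi$-equivariant special test configuration. Equivalently, $u$ is an invariant special valuation with rational values. The degeneration is *neutral* if $A(u)=S_\xi(u)$. A $g$-semistable triple is **$g$-polystable** if all its neutral degenerations come from product test configurations.

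For $\xi,\eta$ in a common torus put $\mathrm{Fut}_\xi(Z;\eta)=-S_\xi(\mathcal N_\eta)$. This is linear in $\eta$, and it depends only on the characters of the torus on the graded pieces of the anticanonical ring. On a $g$-semistable triple it vanishes, as one sees by testing $\pm\eta$. By (F5b), a $\mathbb T_\xi$-invariant special valuation $u$ satisfies
$$A(u)-S_\xi(u)=\mathrm{Fut}_\xi(Z_u;\xi_u).\tag{2.2}$$

**(F7) The second step** ([HL1, Theorem 1.3], [BLXZ, Theorem 1.3 and Remark 5.10], [HL2], in the form recorded in [W]). Let $(Z,\Delta_Z,\xi)$ be $g$-semistable, with weight smooth and positive on the moment polytope. Then it has a $g$-polystable degeneration, unique up to isomorphism, which carries a weighted soliton when $\Bbbk=\mathbb C$. For such weights, polystability can be tested equivariantly for any torus containing $\xi$.

We use (F7) only for statements about $Y_g$.

## 3. Existence

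Fix a profile $g$ and write $\beta=\beta_g$. For a filtration $\mathcal F$ and $u\in\mathrm{Val}$ put
$$\varphi_{\mathcal F}(u)=\sup_{m>0,\ 0\ne s\in R_m}\frac{\mathrm{ord}_{\mathcal F}(s)-u(s)}m .$$
The following lemma is essentially known; compare [W, Theorem 3.8].

**Lemma 3.1.** *We have $\mu(\mathcal F)=\min_{u\in\mathrm{Val}}\big(A(u)+\varphi_{\mathcal F}(u)\big)$. The minimum is attained at a valuation $u$ that is trivial or an lc place of a complement. For this $u$,*
$$\mathcal F(-\mu(\mathcal F))\subset\mathcal N_u,\qquad \mathcal H_g(\mathcal F)\ge\mathcal H_h(\mathcal F)\ge\beta(u).\tag{3.1}$$

*Proof.* Write $\mu=\mu(\mathcal F)$. For every $u$ we have $u(I^{(t)}_\bullet)\ge t-\varphi_{\mathcal F}(u)$, so $\mu\le A(u)+\varphi_{\mathcal F}(u)$. In particular $\mu(\mathcal F_u)\le A(u)$.

If $\mu=\lambda_+$, the trivial valuation gives equality. Otherwise take $u$ as in (F3). The function $t\mapsto u(I_\bullet^{(t)})$ is convex and nondecreasing. It vanishes for $t\ll0$ and equals $A(u)>0$ at $\mu$. So it has a supporting line of positive slope at $\mu$. Rescale $u$ to make this slope $1$. Then
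$$u(s)/m\ge A(u)+\mathrm{ord}_{\mathcal F}(s)/m-\mu\qquad(0\ne s\in R_m).$$
This gives both the equality and the inclusion. The inclusion implies $\mu(\mathcal F_u)\ge A(u)$ and $T(u)-A(u)\ge\lambda_+-\mu>0$. By (F4a), $u$ is an lc place of a complement.

In both cases the inequalities in (3.1) follow from $g\ge h$, the monotonicity of $h$, and (F1). ∎

**Proposition 3.2.** *The function $\beta$ attains its minimum at a valuation that is trivial or an lc place of a complement.*

*Proof.* Let $\sigma$ be a quasi-monomial simplicial cone. For $u,v\in\sigma$, their coordinatewise minimum $w$ satisfies $w\le u$ and $w\le v$. Hence
$$\|G_u-G_v\|_{L^1}\le S(u)+S(v)-2S(w).$$
The functions $G_v$ are locally uniformly bounded and $A$ is linear on $\sigma$. By (F4c), both $\mathrm{DH}_v$ and $\beta(v)$ vary continuously on $\sigma$.

On the compact slice $\{A=1\}$ of $\sigma$, the function $v\mapsto\mathrm{DH}_v([0,\frac12))$ is positive and lower semicontinuous. So it is at least some $\kappa>0$. Uniformly on the slice,
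$$\beta(av)\ge\kappa\, h(a/2)+(1-\kappa)\inf h\longrightarrow\infty\qquad(a\to\infty).$$
Thus $\beta$ has a minimum on $\sigma$.

We have $\beta(v)\ge\mathcal H_h(\mathcal F_v)$ for all $v$. By Lemma 3.1, $\inf\beta$ can be computed on the trivial valuation and the lc places of complements. By continuity, divisorial lc places suffice. By (F4c), the lc places of the $\Gamma_j$ suffice, and these form finitely many cones. ∎

## 4. Speciality and uniqueness

**Lemma 4.1.** *If $v\in\mathrm{Val}$ is nontrivial, $\mathrm{DH}_v$ has no atoms.*

*Proof.* By (F1), the only possible atom is at $T(v)$. Suppose it has mass $\kappa>0$. Choose $B_0,B_1\in|L|_{\mathbb Q}$ with $v(B_0)=0<v(B_1)$, and a rational $\epsilon\in(0,1)$ with $(1-\epsilon)^n>1-\kappa$.

Let $t<T(v)$. For large divisible $m$, a dimension count gives $0\neq s\in R_m$ with $v(s)\ge mt$ and $\mathrm{div}(s)\ge m\epsilon B_0$. The divisor $\frac1m\mathrm{div}(s)-\epsilon B_0+\epsilon B_1$ lies in $|L|_{\mathbb Q}$, so $T(v)\ge t+\epsilon v(B_1)$. Letting $t\to T(v)$ gives a contradiction. ∎

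Consequently, for every $v\in\mathrm{Val}$ and $\mathrm{DH}_v$-almost every $x$, the function $h$ is differentiable at $A(v)-x$ and $W_v$ is continuous at $x$. For trivial $v$ this uses differentiability at $0$.

**Proposition 4.2.** *For $v\in\mathrm{Val}$ the following are equivalent.*

* (a) *$v$ minimizes $\beta$.*
* (b) *$S_v(v)=A(v)$, and $S_v(\mathcal F)\le\mu(\mathcal F)$ for every filtration $\mathcal F$.*
* (c) *$S_v(v)=A(v)$, and $S_v(u)\le A(u)$ for some minimizer $u$ of $\beta$.*

*Proof.* Given $\mathcal F$ and a number $a\ge\mu(\mathcal F)$, put
$$f(t)=\int h\big((1-t)(A(v)-x)+t(a-y)\big)\,d\rho_{\mathcal F_v,\mathcal F},\qquad 0\le t\le1.\tag{4.1}$$
This function is convex and $f(0)=\beta(v)$. Let $\mathcal F_t$ be the geodesic from $\mathcal F_v$ to $\mathcal F$. By (F2) and (3.1), $f(t)\ge\mathcal H_h(\mathcal F_t)\ge\min\beta$. Dominated convergence gives
$$f'(0^+)=Q_v\big[(a-S_v(\mathcal F))-(A(v)-S_v(v))\big].$$
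If $(\mathcal F,a)=(\mathcal F_u,A(u))$, then $f(1)=\beta(u)$.

Assume (a). Then always $f'(0^+)\ge0$. Taking $u=2v$ and $u=v/2$ gives $A(v)=S_v(v)$. Taking $a=\mu(\mathcal F)$ then gives (b).

Since $\mu(\mathcal F_u)\le A(u)$, (b) implies $S_v(u)\le A(u)$ for all $u$, and hence (c).

Under (c) we have $f'(0^+)\ge0$ for that $u$. Convexity gives $\beta(v)\le\beta(u)$, which is (a). ∎

**Proposition 4.3.** *Every quasi-monomial minimizer $v$ of $\beta$ is special.*

*Proof.* We may assume $v$ is nontrivial. Then $A(v)=S_v(v)<T(v)$ by Lemma 4.1. Fix $D\in|L|_{\mathbb Q}$. We claim that $v$ is an lc place of a complement $\Gamma\ge\epsilon D$ for some $\epsilon>0$.

Let $\mathcal F_D$ be the filtration with $\mathrm{ord}(s)=\max\{\lambda:\mathrm{div}(s)\ge\lambda D\}$. Its DH measure gives $[t,1]$ mass $(1-t)^n$, so it has no atom at $0$. Hence $S_v(\mathcal F_D)>0$, even if $W_v$ vanishes somewhere. Choose a rational $0<\epsilon<S_v(\mathcal F_D)$ so small that $(X,\Delta+\epsilon D)$ is log Fano and $A(v)<(1-\epsilon)T(v)$.

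Let $(s_i)$ be a basis of $R_m$ compatible with $\mathcal F_v$ and $\mathcal F_D$. For large $m$ put
$$B_m=\sum_ip_i\frac{\mathrm{div}(s_i)}m,\qquad p_i=\frac{W_v(v(s_i)/m)}{\sum_jW_v(v(s_j)/m)}.$$
By (F2) and the almost everywhere continuity of $W_v$,
$$v(B_m)\to S_v(v)=A(v),\qquad \sum_i p_i\,\mathrm{ord}_{\mathcal F_D}(s_i)/m\to S_v(\mathcal F_D).$$
So for large $m$ we can write $B_m=\epsilon D+(1-\epsilon)B_m'$, where $B'_m$ is a real convex combination of members of $|L|_{\mathbb Q}$.

Fix $u\in\mathrm{Val}$. The $s_i$ with $v(s_i)=\lambda$ give a basis of $\mathrm{gr}_v^\lambda R_m$ and have equal coefficients $p_i\geq0$. The sum of their values $u(s_i)$ is at most the sum of the jumping numbers of the filtration induced by $u$ on $\mathrm{gr}^\lambda_vR_m$. A basis compatible with both $v$ and $u$ attains this bound. Therefore
$$\limsup_m u(B_m)\le S_v(u)\le A(u).$$
Since $v(B_m')-u(B_m')\le\varphi_{\mathcal F_v}(u)$, we obtain
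$$A(v)-A(u)\le\epsilon\big(v(D)-u(D)\big)+(1-\epsilon)\varphi_{\mathcal F_v}(u).$$

Let primes denote invariants of the pair $(X,\Delta+\epsilon D)$. The last inequality says that $A'(u)+\varphi'_{\mathcal F_v}(u)\ge A'(v)$ for all $u$. By Lemma 3.1, $\mu'(\mathcal F_v)=A'(v)$, and our choice of $\epsilon$ gives $A'(v)<T'(v)$. Applying (F4a) to this pair proves the claim.

Now take a log smooth model $\pi:(\tilde X,E)\to(X,\Delta)$ on which $v$ is monomial, and a general very ample divisor $H$ on $\tilde X$. Apply the claim to a divisor $D$ whose support contains $\pi(H)$. Then $\pi^{-1}_*\Gamma$ dominates a positive multiple of $H$, and $v$ is special by (F4b). ∎

**Lemma 4.4.** *Let $v,u\in\mathrm{Val}$, $0<a<T(v)$ and $b\in\mathbb R$. If $(x-a)(y-b)\ge0$ almost everywhere for $\rho=\rho_{\mathcal F_v,\mathcal F_u}$, then $u=(b/a)v$.*

*Proof.* We first show that
$$(v(B)-a)(u(B)-b)\ge0\qquad\text{for all }B\in|L|_{\mathbb Q}.\tag{4.2}$$
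Suppose $B=\frac1k\mathrm{div}(s)$, with $s\in R_k$, has $v(B)>a$ and $u(B)<b$. The opposite case is symmetric. Fix a large integer $q$ and a small $\epsilon>0$. For $j\ge1$ and $m=(q+1)kj$, every nonzero element of $s^{qj}R_{kj}\subset R_m$ satisfies
$$v\ge qkj\,v(B)\ge m(a+\epsilon),\qquad u\le qkj\,u(B)+kj\,T(u)\le m(b-\epsilon).$$
So this subspace lies in $\mathcal F_v^{m(a+\epsilon)}R_m$ and meets $\mathcal F_u^{>m(b-\epsilon)}R_m$ trivially. Hence at least $\dim R_{kj}$ members of a common compatible basis have $v\ge m(a+\epsilon)$ and $u\le m(b-\epsilon)$. Letting $j\to\infty$ gives
$$\rho\{x\ge a+\epsilon,\ y\le b-\epsilon\}\ge(q+1)^{-n}.$$
This contradicts the hypothesis and proves (4.2).

Let $K\subset\mathbb R^2$ be the closure of $\{(v(B),u(B)):B\in|L|_{\mathbb Q}\}$. It is convex. It contains the origin, by taking $B$ general, and it contains a point with $x>a$. By (4.2), the segment from the origin to any point of $K\cap\{x>a\}$ passes through $(a,b)$. So $K\cap\{x>a\}$ lies on the line $y=(b/a)x$. This is a nonempty relatively open subset of the convex set $K$, so all of $K$ lies on that line. Every rational function is a ratio of sections, hence $u=(b/a)v$. ∎

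**Proof of Theorem A(1).** Propositions 3.2 and 4.3 give a special minimizer $v$.

Suppose $(X,\Delta)$ is K-semistable. For any $u$, the tangent line of $h$ at $0$ gives
$$\beta(u)\ge g(0)+g'(0)\big(A(u)-S(u)\big)\ge g(0).$$
So the trivial valuation is a minimizer. If a nontrivial $u$ gives equality, then $A(u)=S(u)$ and $h$ is affine on $[A(u)-T(u),A(u)]$. This interval has $0$ in its interior, so $g$ is affine near $0$.

Suppose $(X,\Delta)$ is K-unstable. Then $v$ is nontrivial and $h$ is not affine on $J=(A(v)-T(v),A(v))$. Indeed, otherwise $W_v=1$ almost everywhere, and Proposition 4.2 would give $S\le A$. There is therefore a point $z\in J$ such that $h$ is affine on no neighbourhood of $z$. We can take $z\ne0$: if $0$ were the only such point, differentiability at $0$ would make $h$ affine on $J$.

Let $u$ be any minimizer. The convex function (4.1) for $(\mathcal F_u,A(u))$ satisfies $f\ge\min\beta=f(0)=f(1)$, so it is constant. Thus $h$ is affine between $A(v)-x$ and $A(u)-y$ for almost every $(x,y)$. In particular, $z$ almost never lies strictly between these two numbers.

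Lemma 4.4 now applies with $a=A(v)-z$ and $b=A(u)-z$. It gives $u=\lambda v$ with $\lambda=b/a$. The equation $b=\lambda a$ reads
$$\lambda A(v)-z=\lambda A(v)-\lambda z.$$
Since $z\neq 0$, we get $\lambda=1$. ∎

In all cases $v_g$ is invariant under $\mathrm{Aut}(X,\Delta)$.

**Proof of Theorem A(2).** Put $v=v_g$. We have $\mu(\mathcal N_v)=0$ by (F4). Truncation at $c>0$ does not change the base ideals for $t\le c$, so $\mu(\mathcal N_v\wedge c)=0$. Hence $\mathcal H_g(\mathcal N_v\wedge c)=\beta(v)$. This is the minimum, by (3.1).

Under the extra hypotheses, let $\mathcal F$ be a minimizer, shifted so that $\mu(\mathcal F)=0$. Equality holds throughout (3.1), so $u=v$ and $\mathcal F\subset\mathcal N_v$. Since $g>h$ on $(-\infty,-c)$, the first equality gives $\lambda_+(\mathcal F)\le c$. Thus $\mathcal F\subset\mathcal N_v\wedge c$. Since $h$ is strictly increasing for $x\geq -c$, the second equality gives $G_{\mathcal F}=G_{\mathcal N_v\wedge c}$ almost everywhere. By (F1) the two filtrations are equivalent. ∎

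## 5. The central fibre

Call $m$ *good* for $(X,\Delta)$ if $mL$ is Cartier and $R_m$ generates $R^{(m)}$. Fix such an $m$. Put $N=\dim R_m$ and $P=\Bbbk[z_1,\dots,z_N]$.

An ordered basis $\mathbf s$ of $R_m$ gives a surjection $P\to R^{(m)}$. Let $I_{\mathbf s}$ be its kernel, and let $I_{\mathbf s,j}\subset P$ be the ideals of the components of $\Delta$. A vector $\xi\in\mathbb R^N$ assigns weights to the variables and induces a quotient filtration $\mathcal F_{\mathbf s,\xi}$ of $R^{(m)}$. Its graded ring is $P/\mathrm{in}_\xi I_{\mathbf s}$, where $\mathrm{in}_\xi$ takes terms of lowest weight.

Let $X_{\mathbf s,\xi}$ be the Proj of this ring. Let $\Delta_{\mathbf s,\xi}$ be the combination, with the coefficients of $\Delta$, of the $(n-1)$-cycles defined by the ideals $\mathrm{in}_\xi I_{\mathbf s,j}$.

We use three standard facts about these Gröbner degenerations.

* A filtration whose graded ring is generated in degree one equals $\mathcal F_{\mathbf s,\xi}$, for any compatible basis $\mathbf s$ with orders $\xi$.
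* For a homogeneous ideal $I$ and $0<t\ll1$,
$$\mathrm{in}_{(1-t)\xi+t\eta}I=\mathrm{in}_\eta\,\mathrm{in}_\xi I.\tag{5.1}$$
* The top-dimensional cycle of a flat limit depends only on the original top-dimensional cycle. So (5.1) also describes iterated degenerations of the boundary.

**Lemma 5.1.** *Suppose $(Z,\Delta_Z)=(X_{\mathbf s,\xi},\Delta_{\mathbf s,\xi})$ is log Fano, and its $m$-th anticanonical Veronese ring is $P/\mathrm{in}_\xi I_{\mathbf s}$. Suppose each $z_i$ has canonical $\xi$-weight $\xi_i$. Then $\mathcal F_{\mathbf s,\xi}=\mathcal N_v$ for a special valuation $v$ with central fibre $(Z,\Delta_Z,\xi)$.*

*Proof.* By (F5a), $\mathcal F_{\mathbf s,\xi}=\mathcal N_v(a)$ for some $v$ and $a$. The valuation $v$ is special by definition. By (F5b), $z_i$ has canonical weight $\xi_i-ma$, so $a=0$. ∎

**Lemma 5.2.** *Let $v$ be special on $X$. Let $u$ be a $\mathbb T_{\xi_v}$-invariant special valuation on $X_v$, with central fibre $(Y,\Delta_Y,\xi_u)$. Let $m$ be good for all three pairs. Then there are a basis $\mathbf s$ of $R_m$, with image $\bar{\mathbf s}$ in $\mathrm{gr}_vR_m$, and vectors $\xi,\eta\in\mathbb R^N$ such that*
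$$\mathcal N_v=\mathcal F_{\mathbf s,\xi},\qquad\mathcal N_u=\mathcal F_{\bar{\mathbf s},\eta},\qquad\mathcal F_{\mathbf s,(1-t)\xi+t\eta}=\mathcal N_{v_t}\quad(0<t\ll1).$$
*Here $v_t$ is special, with central fibre $(Y,\Delta_Y,(1-t)\xi_v+t\xi_u)$. If a torus acting on $(X,\Delta)$ fixes $v$ and $u$, we can arrange that it fixes $v_t$.*

*Proof.* Choose a basis of each $\mathrm{gr}^\lambda_vR_m$ compatible with $u$, and lift these bases to $\mathbf s$. If a torus is given, use eigenvectors. Let $\xi$ and $\eta$ be the orders for $\mathcal N_v$ and $\mathcal N_u$. This gives the first two equalities.

By (5.1), the weight $(1-t)\xi+t\eta$ degenerates $(X,\Delta)$ to $(Y,\Delta_Y)$. By (F5b), the section $z_i$ on $Y$ has canonical weights $\xi_i$ for $\xi_v$ and $\eta_i$ for $\xi_u$. Now apply Lemma 5.1. ∎

**Lemma 5.3.** *A triple $(Z,\Delta_Z,\xi)$ is $g$-semistable if and only if $\mathrm{wt}_\xi$ minimizes $\beta$ on $Z$.*

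*Proof.* The "if" direction is Proposition 4.2(b). Conversely, semistability gives $\mathrm{Fut}_\xi(Z;\xi)=0$, that is, $S_\xi(\mathrm{wt}_\xi)=A(\mathrm{wt}_\xi)$. The minimizer $u$ on $Z$ given by Theorem A(1) is $\mathbb T_\xi$-invariant, so $S_\xi(u)\le A(u)$. Apply Proposition 4.2(c). ∎

**Proof of Theorem A(3).** Let $v$ be special and put $Z=X_v$. By (F5), $\beta_X(v)=\beta_Z(\mathrm{wt}_{\xi_v})$. By (F5d), (3.1) and the monotonicity of $h$, we have $\min\beta_X\ge\min\beta_Z$. So if the central fibre is $g$-semistable, Lemma 5.3 shows that $v$ is a minimizer.

Suppose the central fibre is not $g$-semistable. The invariant special minimizer $u$ on $Z$ then has $\beta_Z(u)<\beta_X(v)$. Take $v_t$ from Lemma 5.2. The function $\zeta\mapsto\beta_Y(\mathrm{wt}_\zeta)$ is convex, being the integral of $h(-\langle\,\cdot\,,\zeta\rangle)$ against the DH measure of the torus action. Therefore
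$$\beta_X(v_t)\le(1-t)\beta_X(v)+t\beta_Z(u)<\beta_X(v),$$
and $v$ is not a minimizer. ∎

## 6. Finiteness

In this section $(X,\Delta)$ is K-unstable.

### An estimate independent of the profile

**Proposition 6.1.** *Let $(Z,\Delta_Z,\xi)$ be $g$-semistable of dimension $n$, with $v=\mathrm{wt}_\xi$ nontrivial. Put $\theta=A(v)/(2T(v))$. Then $\alpha(Z,\Delta_Z)\ge\theta^{n+2}/(2n)$.*

*Proof.* Write $A,T,W$ for $A(v),T(v),W_v$. Since $A=S_v(v)\le T$, we have $\theta\le\frac12$. The DH measure of $\mathcal N_{-\xi}$ is the reflection of that of $\mathcal N_\xi$. Applying (2.1) to it gives $\mathrm{DH}_v([0,A/2])\ge\theta^n$. As $W$ is nonincreasing with integral $1$,
$$W(x)\le\theta^{-n}\qquad\text{for }x\ge A/2.$$
Moreover,
$$A=\int xW\,d\mathrm{DH}_v\le \frac A2+T\int_{x>A/2}W\,d\mathrm{DH}_v,\qquad\text{so}\qquad\int_{x>A/2}W\,d\mathrm{DH}_v\ge\theta.$$

Let $u$ be a nontrivial valuation on $Z$ of finite log discrepancy, and put $\rho=\rho_{\mathcal F_v,\mathcal F_u}$. For $0\le r<1$, (2.1) gives $\mathrm{DH}_u([0,rT(u)))\le1-(1-r)^n\le nr$. Restricting to $x>A/2$, we get
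$$\int_{y\ge rT(u)}W(x)\,d\rho\ \ge\ \theta-nr\theta^{-n}.$$
Integrating over $0\le r\le\theta^{n+1}/n$ yields $S_v(u)\ge T(u)\,\theta^{n+2}/(2n)$. Finally, $A(u)\ge S_v(u)$ by Lemma 5.3 and Proposition 4.2. ∎

**Proof of Theorem B(1).** On $X_g$, and on $Y_g$ when $g$ is regular, the filtration $\mathcal N_{\xi_g}$ has the same DH measure as $\mathcal N_{v_g}$. Its support $[-A,T-A]$ determines $A$ and $T$. So
$$\theta=\frac{A(v_g)}{2T(v_g)}\ge\frac{\alpha(X,\Delta)}2.$$
Proposition 6.1 gives the bound for both $X_g$ and $Y_g$. ∎

All these pairs have the volume of $(X,\Delta)$, and their boundary coefficients have a common denominator. By (F6) we can **fix one $m$ that is good for $X$, for all $X_g$ and for all $Y_g$.**

### Types

Only finitely many monomial ideals of $P$ have a given Hilbert function [Ma]. By the theory of Gröbner bases, there is therefore an integer $d$ such that every homogeneous ideal with the Hilbert function of $I_{\mathbf s}$, or of some $I_{\mathbf s,j}$, is generated in degrees at most $d$. These Hilbert functions do not depend on $\mathbf s$.

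Consider the hyperplanes in $\mathbb R^N$ on which two distinct monomials of the same degree, at most $d$, have equal weight. They partition $\mathbb R^N$ into finitely many relatively open rational cones $\sigma$. For **every** basis $\mathbf s$, the ideals $\mathrm{in}_\xi I_{\mathbf s}$ and $\mathrm{in}_\xi I_{\mathbf s,j}$ are constant for $\xi\in\sigma$, because they are constant in degrees at most $d$. We write $\mathrm{in}_\sigma$ for them. They are invariant under the diagonal torus $\mathbb T_\sigma$ whose cocharacters span the same space as $\sigma$.

Suppose $\mathcal F_{\mathbf s,\xi}=\mathcal N_v$, where $v$ is special and $m$ is good for $X_v$. The **type** of $(\mathbf s,\xi)$ is the following triple $(\sigma,\mathfrak m,\chi)$.

* $\sigma$ is the cone containing $\xi$.
* $\mathfrak m$ is the initial monomial ideal of $\mathrm{in}_\sigma I_{\mathbf s}$ for the lexicographic order.
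* $\chi$ is the character of $\mathbb T_\sigma$ by which the coordinate and canonical linearizations of $\mathcal O_{X_v}(1)$ differ. Thus $z_i$, of coordinate weight $e_i$, has canonical weight $e_i-\chi$.

By (F5b), $\langle\chi,\xi\rangle=0$. The monomials outside $\mathfrak m$ form an eigenbasis of $P/\mathrm{in}_\sigma I_{\mathbf s}$. So the type determines the canonical character of $\mathbb T_\sigma$ on every graded piece of this ring.

*There are finitely many types.* This is clear for $\sigma$ and $\mathfrak m$. For each $\eta\in N_{\mathbb R}(\mathbb T_\sigma)$, (F5c) and base point freeness give
$$\min_i\langle e_i-\chi,\eta\rangle=-mA(\mathrm{wt}_\eta)\le0.$$
So the lattice point $\chi$ lies in the convex hull of the $e_i$, which leaves finitely many choices.

**Proof of Theorem B(2).** Each $\mathcal N_{v_g}$ has the form $\mathcal F_{\mathbf s,\xi}$. For each type $i=(\sigma,\mathfrak m,\chi)$ that arises in this way, fix one basis $\mathbf s_i$ realizing it. Let $(Z_i,\Delta_i)$ be the corresponding central fibre, and put $\mathbb T_i=\mathbb T_\sigma$ and $C_i=\sigma\cap\chi^\perp$. By Lemma 5.1, every $\xi\in C_i$ gives a special valuation $v_{i,\xi}$ with $\mathcal N_{v_{i,\xi}}=\mathcal F_{\mathbf s_i,\xi}$. Its central fibre is $(Z_i,\Delta_i,\xi)$.

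Now let $g$ be any profile, with $\mathcal N_{v_g}=\mathcal F_{\mathbf s,\xi}$ of type $i$. The filtrations $\mathcal F_{\mathbf s,\xi}$ and $\mathcal F_{\mathbf s_i,\xi}$ have the same jumping numbers in every degree, namely the $\xi$-weights of the monomials outside $\mathfrak m$. Since $\beta_g(v)=\int h(-t)\,\mathrm{DH}_{\mathcal N_v}(dt)$, we get $\beta_g(v_{i,\xi})=\beta_g(v_g)$. Uniqueness in Theorem A(1) gives $v_g=v_{i,\xi}$. ∎

### The polystable limits

The *rank* of a pair is the dimension of a maximal torus of its automorphism group.

**Lemma 6.2.** *Let $g$ be regular, and let $(Y,\Delta_Y,\xi)$ be a neutral degeneration of $(X_g,\Delta_g,\xi)$, where $\xi=\xi_g$. If $(Y,\Delta_Y)$ and $(Y_g,\Delta_{Y_g})$ have the same rank, they are isomorphic.*

*Proof.* We first show that every neutral degeneration $Y$ is $g$-semistable. Let $\eta$ be the vector on $Y$ induced by the degeneration. Then $\mathrm{Fut}_\xi(Y;\eta)=\mathrm{Fut}_\xi(Y;\xi)=0$. Let $u$ be the invariant special minimizer of $\beta$ on $Y$. Composing the degeneration with $u$ by Lemma 5.2 gives invariant special valuations $u_t$ on $X_g$. By (2.2) and linearity,
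$$0\le A(u_t)-S_\xi(u_t)=\mathrm{Fut}_\xi\big(Y_u;(1-t)\eta+t\xi_u\big)=t\big(A(u)-S_\xi(u)\big).$$
Proposition 4.2(c) and Lemma 5.3 show that $Y$ is $g$-semistable.

Suppose $Y$ is not $g$-polystable. Choose a maximal torus $\mathbb T$ containing $\xi$ and $\eta$. By (F7), $Y$ has a non-product, $\mathbb T$-equivariant, neutral special test configuration. Its central fibre has strictly larger rank. Indeed, otherwise the new one-parameter subgroup would lie in $\mathbb T$. A twist of the test configuration would then act trivially on the central fibre and hence be trivial, so the original would be a product.

By Lemma 5.2 with $t$ rational, and (2.2), this central fibre is again a neutral degeneration of $X_g$. Ranks are at most $n$, so repeating the step ends at a $g$-polystable degeneration of $X_g$. By (F7) this is $Y_g$, which then has larger rank than $Y$. This contradicts the hypothesis. Hence $Y$ is $g$-polystable, and it is isomorphic to $Y_g$ by (F7). ∎

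**Proof of Theorem B(3).** For regular $g$, apply Lemma 5.2 to the two steps $X\rightsquigarrow X_g\rightsquigarrow Y_g$. We get $(\mathbf s,\xi,\eta)$ with $\eta$ rational. Attach to $g$ the following data:

* the type of $(\mathbf s,\xi)$;
* the type $(\sigma,\mathfrak m,\chi)$ of $(\mathbf s,(1-t)\xi+t\eta)$ for $0<t\ll1$;
* the rank of $(Y_g,\Delta_{Y_g})$.

There are finitely many possibilities. Note that $\xi$ and $\eta$ lie in the span of $\sigma$ and are annihilated by $\chi$.

Suppose $g$ and $\tilde g$ have the same data, coming from $(\mathbf s,\xi,\eta)$ and $(\tilde{\mathbf s},\tilde\xi,\tilde\eta)$. The proof of (2) shows that $\mathcal F_{\mathbf s,\tilde\xi}=\mathcal N_{v_{\tilde g}}$, so $X_{\tilde g}=X_{\mathbf s,\tilde\xi}$. By (5.1),
$$\mathrm{in}_{\tilde\eta}\,\mathrm{in}_{\tilde\xi}\,I_{\mathbf s}=\mathrm{in}_\sigma I_{\mathbf s},$$
and likewise for the boundary ideals. The right side defines $Y_g$. By Lemma 5.1 applied to $X_{\tilde g}$, the weight $\tilde\eta$ therefore exhibits $(Y_g,\Delta_{Y_g},\tilde\xi)$ as a degeneration of $(X_{\tilde g},\Delta_{\tilde g},\tilde\xi)$.

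The type determines the torus characters. So, computing with the profile $\tilde g$,
$$\mathrm{Fut}_{\tilde\xi}(Y_g;\tilde\eta)=\mathrm{Fut}_{\tilde\xi}(Y_{\tilde g};\tilde\eta)=0.$$
By (2.2) the degeneration is neutral. Lemma 6.2 gives $(Y_g,\Delta_{Y_g})\cong(Y_{\tilde g},\Delta_{Y_{\tilde g}})$. ∎

## 7. The $L^2$-optimal destabilizer, and two examples

**Proof of Corollary C.** Here $c=1$. Put $b=\beta_g(v_g)$. We have $b>0$, because $\mathrm{DH}_{v_g}([0,A(v_g)])>0$. We have $b<1$, because the trivial valuation is not a minimizer. For $a>0$,
$$\mathcal H_g(a\mathcal F)=1+2a\,\mathbf D(\mathcal F)+a^2\big(\mathbf D(\mathcal F)^2+\|\mathcal F\|_2^2\big).$$
If $\mathbf D(\mathcal F)<0$, minimizing over $a$ and using Theorem A(2) gives
$$\frac{\|\mathcal F\|_2^2}{\mathbf D(\mathcal F)^2+\|\mathcal F\|_2^2}\ge b.$$
In particular $\|\mathcal F\|_2>0$. Equality holds exactly when a rescaling of $\mathcal F$ minimizes $\mathcal H_g$. The filtration $\mathcal N_{v_g}\wedge1$ has $\mathcal H_g=b<1$, so its Ding invariant is negative. All the assertions now follow from Theorem A(2). ∎

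Approximation of filtrations by test configurations [W, Lemma 4.1] shows that the supremum over test configurations is the same. For a K-unstable complex Fano manifold, Hisamoto's equality [Hi, Theorem A] thus becomes
$$\inf_{\omega\in c_1(X)}\frac1{\int\omega^n}\int_X(e^{\rho_\omega}-1)^2\,\omega^n=\frac1{\beta_g(v_g)}-1,$$
where $\rho_\omega$ is the normalized Ricci potential.

**Example 7.1 (truncation is necessary).** Take $(\mathbb P^1,(1-b)p)$ with $0<b<\frac12$ rational, and $g=(1+x)^2$. By invariance under automorphisms, $v_g=\lambda\,\mathrm{ord}_p$. The convex function
$$\beta_g(\lambda\,\mathrm{ord}_p)=\frac1{1+b}\int_{-b}^1\max\{1-\lambda y,0\}^2\,dy$$
equals $\frac{(1+\lambda b)^3}{3\lambda(1+b)}$ for $\lambda\ge1$. So it is minimized at $\lambda=1/(2b)$. The DH measure of $\mathcal N_{v_g}\wedge1$ has an atom of mass $(1-2b)/(1+b)\in(0,1)$. By Lemma 4.1 and Theorem A(2), no filtration $\mathcal F_u$ with $u\in\mathrm{Val}$ minimizes $\mathcal H_g$.

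**Example 7.2 (the degeneration depends on $g$).** Let $Q=\{x_0x_2=x_1^2\}\subset\mathbb P^2$ and $\ell_i=\{x_i=0\}$. For rational $\gamma\in(\frac56,1)$ put $\delta=\frac34(3-2\gamma)<1$ and
$$(X,\Delta)=\big(\mathbb P^2,\ \gamma Q+\tfrac\delta3\ell_0\big).$$
This is a log Fano pair, and $L$ has degree $\delta$. A maximal torus of its automorphism group is $\mathbb G_m$, acting with weights $(-1,0,1)$.

Let $y\in[-1,1]$ be the weight of a form divided by its degree. The DH measure is $(1-|y|)\,dy$, and the normalized canonical weight is $\delta(y-\frac13)$. For $g$ in Wang's class, exactly one $\xi$ has vanishing Futaki invariant. Its weight is $W_g\propto g'(\lambda(y-\frac13))$, where $\lambda\neq0$ is chosen so that the probability measure $W_g(y)(1-|y|)\,dy$ has mean $\frac13$. Let $\epsilon_g\in(\frac13,1)$ be the mean of $|y|$ for this measure. It does not depend on $\gamma$.

Every invariant valuation is a twist of a multiple of $\mathrm{ord}_E$, where $E$ is $\ell_1$, $\ell_2$ or a smooth conic in the pencil $\langle x_0x_2,x_1^2\rangle$. Twisting changes $A-S_\xi$ by the Futaki invariant [Li, HL2], which is zero here. For $E\ne Q$ we have $S_\xi(E)\le T(E)\le\delta<1=A(E)$. On the weight space $y$, the normalized orders along $Q$ equidistribute in $[0,\delta(1-|y|)/2]$. Hence $S_\xi(Q)=\delta(1-\epsilon_g)/4$, while $A(Q)=1-\gamma$.

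By Proposition 4.2(c) and Lemma 5.3, the pair is $g$-semistable for some $\xi$ exactly when
$$\epsilon_g\ge1-4(1-\gamma)/\delta.\tag{7.1}$$
It is $g$-polystable when the inequality is strict. As $\gamma$ varies, the right side takes a dense set of values in $(\frac13,1)$.

Take $g_1=e^x$ and $g_2=e^x+e^{2x}$, both in Wang's class. The ratio $W_{g_2}/W_{g_1}$ is strictly convex, and the two measures have the same mass and mean. So $W_{g_2}-W_{g_1}$ has sign pattern $+,-,+$. Subtracting from $|y|$ its affine interpolant at the two sign changes shows that $\epsilon_{g_2}>\epsilon_{g_1}$.

Choose $\gamma$ so that the right side of (7.1) lies strictly between these two numbers. Then $X_{g_2}$ and $Y_{g_2}$, with their boundaries, are both $(X,\Delta)$. Neither $X_{g_1}$ nor $Y_{g_1}$ is isomorphic to it as a pair.
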